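\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Hs}{\mathbb H}
\newcommand{\Ls}{\mathbb L}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Dt}{\Delta t}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\bM}{\mathbf M}
\newcommand{\bB}{\mathbf B}
\newcommand{\bV}{\mathbf V}
\newcommand{\K}{\mathsf K}

\begin{document}

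\title{Well-posedness and fully discrete approximation of the 2D Euler equations with time-correlated transport noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the two-dimensional Euler equations on $\T^2$ when the vorticity is also advected by a stationary Gaussian velocity field that is H\"older continuous in space \emph{and time}. Its Fourier modes are Ornstein--Uhlenbeck processes with energy spectrum $|m|^{-1-2\beta}$ and correlation time $|m|^{-z}$. If $\beta>0$, $z>1$ and $2\beta+z<2-2/p$, then for any positive amplitude of the field and any initial vorticity in $\Ls^p$ there is exactly one adapted solution. It is the limit, with explicit rates, of the Navier--Stokes solutions and of a fully discrete scheme. Every $p>2$ is covered by a suitable field. Thus noise need not be white in time to restore uniqueness. The main ingredient is a random $C^1$ change of coordinates in which the equation satisfies the coercivity estimate of the Kraichnan model.
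\end{abstract}

\section{Introduction}

The 2D incompressible Euler equations in vorticity form are
\[
\partial_t\omega+u\cdot\nabla\omega=g,\qquad u=\K\omega:=\nabla^\perp\Delta^{-1}\omega .
\]
Bounded vorticity determines a unique solution \cite{Yud}. For vorticity in $\Ls^p$, $1<p<\infty$, weak solutions exist \cite{DM}, but uniqueness is lost. Vishik \cite{Vis} gave forced counterexamples in the plane for every $2<p<\infty$, and unforced counterexamples are the subject of the recent preprints \cite{Choi,Coi,HQSZ}. Without uniqueness, compactness arguments give convergence of viscous or numerical approximations only along subsequences.

Transport noise can repair this. Coghi and Maurelli \cite{CM} added a Kraichnan velocity \cite{Kra}, which is white in time and of spatial regularity $\alpha\in(0,1)$. They showed that it dissipates a negative Sobolev norm of $\omega$ and deduced pathwise uniqueness for certain $\alpha$ and $p$. The range was enlarged in \cite{JL,BGM,BG,GLP}, and for $p\ge2$ it now consists of all $\alpha\le1-1/p$. The torus is treated by Luo and Tang \cite{LT}. Chaudhary, Koley and Prohl \cite{CKP} proved a discrete version of the coercivity estimate of \cite{CM} and obtained subsequential convergence of an implementable scheme for finite-energy data.

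In all these works the noise stands for unresolved turbulent eddies. However, a white-in-time velocity has no value at any instant, and real eddies have a positive lifetime. This idealization is not a detail of the proofs: the coercivity comes entirely from the second-order term in It\^o's formula. For a continuous velocity field that term is absent, and each realization gives a time-reversible PDE with a rough coefficient. It is therefore natural to ask whether the regularization is an artifact of white noise.

Time-correlated Gaussian flows are a standard model in the physics literature \cite{CGHKV}. Their white-noise limits are studied in \cite{Fan,FP}, and their mixing properties in \cite{Pap}. These results concern correlation times that are small or tend to zero, and do not give uniqueness for the Euler equations at a fixed correlation time. Rowan \cite{Row} showed that some time-correlated versions of Kraichnan's model lose its anomalous diffusion. Armstrong and Vicol \cite{AV} obtained anomalous diffusion of a passive scalar in a specially constructed H\"older flow. To our knowledge, no continuous velocity field has been shown to restore uniqueness for the Euler equations.

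\subsection{Aims and contributions of this work}

We consider
\begin{equation}\label{eq:euler}
\partial_t\omega+(u+Z)\cdot\nabla\omega=g,\qquad u=\K\omega,\qquad \omega(0)=\omega_0
\qquad\text{on }\T^2 .
\end{equation}
Here $Z$ is a stationary, homogeneous, divergence-free Gaussian field. At wave number $|m|$ its energy spectrum is proportional to $|m|^{-1-2\beta}$ and its correlation time to $|m|^{-z}$. The two constants of proportionality are arbitrary. Since $Z$ is H\"older continuous in $(t,x)$, equation \eqref{eq:euler} contains no stochastic integral.

The first main contribution is well-posedness (Theorem~\ref{thm:main}). Suppose that
\begin{equation}\label{eq:range}
\beta>0,\qquad z>1,\qquad \alpha:=\beta+\frac z2<1-\frac1p .
\end{equation}
Then \eqref{eq:euler} has exactly one adapted solution for each $\omega_0\in\Ls^p$ and $g\in\Ls^\infty_t\Ls^p_x$. The number $\alpha$ is the exponent of the Kraichnan noise with the same eddy diffusivity at each scale. Up to the endpoint, the relation between $\alpha$ and $p$ is therefore the one known for white noise. For each $p>2$ and each $\beta<1/2-1/p$ there are admissible values of $z$. In particular all of Vishik's exponents are covered, and so is Kolmogorov's spectrum $\beta=1/3$ when $p>6$.

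The second contribution is convergence of whole families of approximations. The Navier--Stokes solutions converge at rate $\nu^{1/2}$. The linearly implicit scheme \eqref{eq:scheme} converges at rate $h^{\beta'}+\Dt^{\beta'/z}$ for every $\beta'<\beta$, with no CFL condition.

Both results rest on Proposition~\ref{prop:Phi}. Given an adapted H\"older field $u$, we construct adapted $C^1$ diffeomorphisms $\Phi(t,\cdot)$, close to the identity, such that
\[
\mathrm d\Phi+(u+Z)\cdot\nabla\Phi\dd t=b\dd t+\bB\cdot\mathrm dW .
\]
The noise $\bB$ is close to a Kraichnan noise of exponent $\alpha$. The drift $b$ is H\"older continuous with exponent larger than the critical value $2\alpha-1$. In the coordinates $\Phi$, fluid particles are thus driven by white noise, and a negative Sobolev norm is dissipated (Theorem~\ref{thm:coercive}). The difficulty is that $Z$ has infinitely many scales, and each is swept by the larger ones and by the unknown velocity $u$. We correct for sweeping to high order, and we treat neighbouring scales by an explicit quadratic corrector.

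Several ideas come from elsewhere. Removing a drift by a change of variables is due to Zvonkin \cite{Zvo}, and was applied to transport equations in \cite{FGP}. Our correctors are perturbed test functions in the sense of \cite{PSV}. Expansions in material derivatives are used in \cite{AV}. The splitting into low, neighbouring and high frequencies follows paracontrolled calculus \cite{GIP}. The sign in Lemma~\ref{lem:white} is the computation of \cite{CM,GGM}.

Section~\ref{sec:setup} defines the noise, and Section~\ref{sec:scheme} the scheme. Section~\ref{sec:coercive} contains the change of coordinates and the coercivity estimate. Section~\ref{sec:stab} turns these into a stability estimate, from which Section~\ref{sec:conv} derives the main theorem. Two technical lemmas are proved in the appendix.

\section{Mathematical setup}\label{sec:setup}

We work on $\T^2=(\R/2\pi\Z)^2$ and on a finite time interval $[0,T]$. Fix $\kappa,\lambda>0$, and $\beta>0$, $z>1$ with $\alpha=\beta+z/2<1$. Set
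\begin{equation}\label{eq:exponents}
\theta:=\beta+z-1,\qquad \rho:=2\alpha-1=\beta+\theta .
\end{equation}
Then $0<\beta<\theta<z/2<1$ and $0<\rho<\alpha$. We also fix a number $a\in(\theta/z,1/2)$.

Let $\mathcal I=(\Z^2\setminus\{0\})\times\{c,s\}$ and $e_m=m^\perp/|m|$. Define
\[
\sigma_{(m,c)}(x)=\kappa|m|^{-1-\beta}e_m\cos(m\cdot x),\qquad
\sigma_{(m,s)}(x)=\kappa|m|^{-1-\beta}e_m\sin(m\cdot x).
\]
With $\Lambda:=\lambda(-\Delta)^{z/2}$ we have $\Lambda\sigma_k=\lambda_k\sigma_k$, where $\lambda_k=\lambda|m|^z$. Note that $\sigma_k\cdot\nabla\sigma_k=0$.

Let $(\Omega,\mathcal F,(\mathcal F_t),\PP)$ satisfy the usual conditions and carry independent real $(\mathcal F_t)$-Brownian motions $W=(W_k)_{k\in\mathcal I}$. The velocity field is
\begin{equation}\label{eq:Z}
Z(t,x):=\sum_{k\in\mathcal I}X_k(t)\sigma_k(x),\qquad
\mathrm dX_k=-\lambda_kX_k\dd t+\sqrt{2\lambda_k}\dd W_k ,
\end{equation}
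where the $X_k(0)$ are independent, standard Gaussian and $\mathcal F_0$-measurable.

\subsection{Functional setting}

We write $\|\cdot\|_q$ for the norm of $\Ls^q(\T^2)$, and $\|f\|_{\Hs^s}^2=\sum_n\langle n\rangle^{2s}|\widehat f(n)|^2$. The spatial H\"older seminorm is $[\cdot]_\gamma$. The space $C^{\gamma/2,\gamma}$ consists of functions that are $\gamma/2$-H\"older in $t$ and $\gamma$-H\"older in $x$. Bold letters denote sequences of vector fields indexed by $\mathcal I$. They are viewed as functions with values in $\ell^2(\mathcal I;\R^2)$, and $\bB\cdot\mathrm dW=\sum_kB_k\dd W_k$. Constants may always depend on $\beta,z,\kappa,\lambda,a,T$.

The letters $N,N'$ range over $\{1,2,4,\dots\}$. Let $\mathcal I_N$ be the set of indices with $N\le|m|<2N$, and put
\[
Z_N:=\sum_{k\in\mathcal I_N}X_k\sigma_k,\qquad Y_{N,n}:=\Lambda^{-n}Z_N,\qquad Y_N:=Y_{N,1},\qquad
\bM_N:=\Big(\mathbf 1_{k\in\mathcal I_N}\sqrt{2/\lambda_k}\,\sigma_k\Big)_{k\in\mathcal I}.
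\]
By \eqref{eq:Z},
\begin{equation}\label{eq:dY}
\mathrm dY_{N,n}=-Y_{N,n-1}\dd t+\Lambda^{1-n}\bM_N\cdot\mathrm dW\qquad(n\ge0).
\end{equation}
The field $\sum_N\bM_N$ is a Kraichnan noise with spectral density proportional to $|m|^{-2-2\alpha}$. For $l\ge0$, $n\in\Z$, $s\ge0$, and $f$ with Fourier support in $\{N\le|m|<2N\}$, we have
\begin{equation}\label{eq:bern}
\|\nabla^l\Lambda^ne^{-s\Lambda}f\|_\infty\le C_{l,n}N^{l+nz}e^{-csN^z}\|f\|_\infty,\qquad
\|\nabla^l\Lambda^ne^{-s\Lambda}\bM_N\|_\infty\le C_{l,n}N^{l+nz-\alpha}e^{-csN^z}.
\end{equation}
The first bound is Bernstein's inequality for a smooth multiplier on an annulus. The second follows by summing squares.

For $0<\eta<\beta$ define the adapted, nondecreasing, left-continuous process
\[
\mathcal R_\eta(t):=\sup_NN^{\beta-\eta}\Big(\sup_{s\le t}\|Z_N(s)\|_\infty
+\sup_{s<s'\le t}\frac{\|Z_N(s)-Z_N(s')\|_\infty}{(N^z|s-s'|)^a}\Big).
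\]
By Lemma~\ref{lem:gauss}, $\mathcal R_\eta(T)<\infty$ almost surely. Summing over $N$ and using $za>\beta$ gives, for $s,s'\le t$,
\begin{equation}\label{eq:Zholder}
\|Z(s)\|_\infty\le C\mathcal R_\eta(t),\qquad
|Z(s,x)-Z(s',x')|\le C\mathcal R_\eta(t)\big(|x-x'|^{\beta-\eta}+|s-s'|^{(\beta-\eta)/z}\big).
\end{equation}

\section{Fully discrete scheme on $\T^2$}\label{sec:scheme}

In this section $g=0$, the exponent $p<\infty$ satisfies \eqref{eq:range}, and $\omega_0\in\Ls^p$ has mean zero. Divide $\T^2$ into squares $Q$ of side $h\le1$. Let $\Dt\le1$ and $t_n=n\Dt$. The unknown $\omega^n$ takes a constant value $\omega^n_Q$ on each square, and $\omega^0$ consists of the cell averages of $\omega_0$.

Given $\omega^n$, set
\[
v^n:=\K\omega^n+\sum_{N\le1/h}Z_N(t_n).
\]
For an edge $e$ of $Q$, let $v^n_{Q,e}$ be the average over $e$ of the outer normal component of $v^n$. Let $\omega_e^{n+1}$ be the value of $\omega^{n+1}$ in the cell upwind of $e$. The scheme is
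\begin{equation}\label{eq:scheme}
\boxed{\ \omega_Q^{n+1}-\omega_Q^n+\frac{\Dt}{h}\sum_{e\subset\partial Q}v^n_{Q,e}\,\omega_e^{n+1}=0 .\ }
\end{equation}
We denote by $\omega_h$ the piecewise linear interpolant in time.

\begin{remark}[Implementation]
Each step is a linear system. The fluxes $hv^n_{Q,e}$ are differences of values of the stream function at the vertices. Only finitely many $X_k(t_n)$ occur, and they can be sampled exactly. Since $\omega^{n+1}$ is $\mathcal F_{t_n}$-measurable, $\omega_h$ is adapted.
\end{remark}

The next lemma is the usual weak BV estimate for upwind schemes \cite{EGH}, in the form we need.

\begin{lemma}[Stability and consistency]\label{lem:scheme}
The scheme is uniquely solvable and preserves the mean, and $\|\omega_h(t)\|_p\le\|\omega_0\|_p$. Moreover
\[
\partial_t\omega_h+\dv\big((\K\omega_h+Z)\omega_h\big)=\dv f_h
\]
with an adapted $f_h$. On the event $\{\mathcal R_\eta(t)\le R\}$,
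\[
\int_0^t\|f_h\|_2^2\dd s\le C\big(h^{2(\beta-\eta)}+\Dt^{2(\beta-\eta)/z}\big),
\]
where $C$ depends on $R$, $\eta$, $p$ and $\|\omega_0\|_p$.
\end{lemma}

\begin{proof}
Since $\sum_ev^n_{Q,e}=0$, the matrix of \eqref{eq:scheme} has nonpositive off-diagonal entries, and all its row and column sums equal $1$. Its inverse therefore exists and is doubly stochastic. This proves the first assertions. Multiplying \eqref{eq:scheme} by $2h^2\omega_Q^{n+1}$ and summing gives
\begin{equation}\label{eq:BV}
\sum_n\|\omega^{n+1}-\omega^n\|_2^2+h\Dt\sum_n\sum_e|v^n_e|\,[\omega^{n+1}]_e^2\le\|\omega_0\|_2^2,
\end{equation}
where $[\cdot]_e$ is the jump across $e$.

For $t\in(t_n,t_{n+1})$, let $J$ be the vector field whose $i$-th component is, on each cell, an affine function of $x_i$ alone, and whose outer normal component on $e\subset\partial Q$ is $v^n_{Q,e}\omega_e^{n+1}$. Then $\partial_t\omega_h+\dv J=0$, and we take $f_h:=(\K\omega_h+Z)\omega_h-J$. On a cell $Q$,
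\[
|f_h|\le C\sum_{e\subset\partial Q}|v_e^n|\,|[\omega^{n+1}]_e|+C\|v^n\|_\infty|\omega^{n+1}-\omega^n|
+C\Big(\operatorname*{osc}_Qv^n+|\K\omega_h+Z-v^n|\Big)|\omega_h| .
\]
By \eqref{eq:BV}, the first two terms contribute $C(h+\Dt)$ to $\int\|f_h\|_2^2$. The velocity $\K\omega^n$ is bounded in $C^{1-2/p}$, and $1-2/p>\beta$. Together with \eqref{eq:Zholder}, this gives
\[
\operatorname*{osc}_Qv^n+\Big|Z(t)-\sum_{N\le1/h}Z_N(t_n)\Big|\le C\big(h^{\beta-\eta}+\Dt^{(\beta-\eta)/z}\big).
\]
Finally, $\|\omega_h\,\K(\omega_h-\omega^n)\|_2\le C\|\omega_0\|_p\|\omega^{n+1}-\omega^n\|_2$, which contributes $C\Dt$. Since $\beta<1/2$, the claim follows.
\end{proof}

\section{Coercivity estimate}\label{sec4}\label{sec:coercive}

From now on $\eta>0$ is small, depending on $\beta,z,a$, and
\[
\gamma:=\rho+\eta .
\]
For $R\ge1$, we call a pair $(u,\tau)$ \emph{$R$-admissible} if $u$ is an adapted continuous vector field, $\tau\le T$ is a stopping time, and
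\begin{equation}\label{eq:adm}
\mathcal R_\eta(\tau)\le R,\qquad \|u\|_{C^{\gamma/2,\gamma}([0,\tau]\times\T^2)}\le R\qquad\text{on }\{\tau>0\}.
\end{equation}
No equation is imposed on $u$, and it may depend on the past of $Z$ in any way.

\subsection{A random change of coordinates}

\begin{proposition}\label{prop:Phi}
Let $R\ge1$ and $0<\delta\le1/2$. There are deterministic constants $N_0$ and $C$ with the following property. For every $R$-admissible pair $(u,\tau)$ there are adapted periodic fields $\chi$, $b$, $\bB$, defined for $t\le\tau$ on $\{\tau>0\}$, such that $\chi(t)\in C^1$ and
\begin{equation}\label{eq:Phibounds}
\|\nabla\chi\|_\infty\le\delta,\qquad \|\bB-\bM\|_{C^\alpha}\le\delta,\qquad \|b\|_{C^\gamma}\le C,
\qquad\text{where }\bM:=\sum_{N\ge N_0}\bM_N .
\end{equation}
For every $x$, the process $\Phi(t,x):=x+\chi(t,x)$ satisfies
\begin{equation}\label{eq:dPhi}
\mathrm d\Phi+(u+Z)\cdot\nabla\Phi\dd t=b\dd t+\bB\cdot\mathrm dW .
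\end{equation}
\end{proposition}

\begin{proof}
All estimates below are pathwise, for $t\le\tau$ on $\{\tau>0\}$. Implicit constants may depend on $R$ and $\eta$, but not on $N$ or $N_0$. In exponents, $O(\eta)$ denotes a quantity bounded by $\eta$ times a constant depending only on $\beta,z,a$. We write $v=u+Z$.

\medskip
\noindent\textbf{Step 1: scales.}
Let
\[
c_0:=\min\{1-\theta,\ za-\theta\}>0,\qquad \varepsilon:=8\eta/c_0,\qquad s_N:=N^{-z+\eta}\le N^{-1}.
\]
Write $N'\ll N$ if $N'<N^{1-\varepsilon}$, and $N'\sim N$ if neither $N'\ll N$ nor $N\ll N'$. For each $N$ this splits the noise as $Z=Z_{\ll N}+Z_{\sim N}+Z_{\gg N}$. By \eqref{eq:bern} and \eqref{eq:adm},
\begin{equation}\label{eq:sizes}
\|\nabla^lY_{N,n}\|_\infty\lesssim N^{l-\beta-nz+\eta}\quad(l,n\ge0),\qquad
\|\nabla^lZ_{\sim N}\|_\infty\lesssim N^{l-\beta+O(\eta)}\quad(l\le2).
\end{equation}
The increments between times $t$ and $t'$ obey the same bounds with the extra factor $(N^z|t-t'|)^a$.

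Fix a probability density $\phi\in C_c^\infty((0,1)\times B_1)$. Extend every process to $t<0$ by its value at $t=0$, and define
\[
\mathcal S_Nf(t,x):=\iint\phi(s,y)f(t-s_Ns,\,x-y/N)\dd s\dd y .
\]
This mollifier uses only the past, so it preserves adaptedness. Let $\operatorname{osc}_Nf$ be the supremum of $|f(t,x)-f(t',x')|$ over $t,t'\le\tau$ with $|t-t'|\le s_N$ and $|x-x'|\le1/N$. Then
\begin{equation}\label{eq:moll}
|f-\mathcal S_Nf|\le\operatorname{osc}_Nf,\qquad
|\partial_t^i\nabla^l\mathcal S_Nf|\lesssim s_N^{-i}N^l\operatorname{osc}_Nf\quad(i+l\ge1).
\end{equation}
For $\mu\in\{\beta,\theta\}$, the choice of $\varepsilon$ gives
\begin{equation}\label{eq:gain}
\sum_{N'\ll N}(N')^{-\mu+\eta}\Big[\frac{N'}N+\big((N')^zs_N\big)^a\Big]
\lesssim N^{-\mu+2\eta-c_0\varepsilon}=N^{-\mu-6\eta}.
\end{equation}
In particular,
\begin{equation}\label{eq:oscZ}
\operatorname{osc}_NZ_{\ll N}+N^{-1}\|\nabla Z_{\ll N}\|_\infty\lesssim N^{-\beta-6\eta}.
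\end{equation}

\medskip
\noindent\textbf{Step 2: definition of the correctors.}
We define $\chi_N$ recursively for $N\ge N_0$. Set
\[
P_N:=I+\sum_{N_0\le N'\ll N}\nabla\chi_{N'},\qquad \Psi_N:=\mathcal S_NP_N,\qquad \bar v_N:=\mathcal S_N(u+Z_{\ll N}),
\]
with the convention $(\nabla\chi)w=w\cdot\nabla\chi$. For a time-independent vector field $f$, let
\[
\mathcal A_nf:=(\partial_t+\bar v_N\cdot\nabla)^{n-1}(\Psi_Nf)\qquad(n\ge1).
\]
Thus $\mathcal A_n=\sum_{|j|\le n-1}c_{n,j}(t,x)\partial^j$ is a spatial differential operator whose coefficients are adapted and smooth in $(t,x)$. We apply it to time-dependent fields at each fixed time. With $n_0:=\lceil2/\eta\rceil+2$, define
\[
\chi_N^1:=\sum_{n=1}^{n_0}\mathcal A_nY_{N,n},\qquad
V_N:=\int_0^\infty\big(e^{-s\Lambda}Z_{\sim N}\big)\cdot\nabla\big(e^{-s\Lambda}Y_N\big)\dd s,
\]
and
\[
\chi_N^2:=\Psi_NV_N,\qquad \chi_N:=\chi_N^1+\chi_N^2 .
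\]

By \eqref{eq:dY},
\[
\mathrm d(\mathcal A_nY_{N,n})+\bar v_N\cdot\nabla(\mathcal A_nY_{N,n})\dd t
=(\mathcal A_{n+1}Y_{N,n}-\mathcal A_nY_{N,n-1})\dd t+\mathcal A_n\Lambda^{1-n}\bM_N\cdot\mathrm dW .
\]
The sum over $n$ telescopes:
\begin{equation}\label{eq:dchi1}
\mathrm d\chi_N^1+\bar v_N\cdot\nabla\chi_N^1\dd t
=(\mathcal A_{n_0+1}Y_{N,n_0}-\Psi_NZ_N)\dd t+\sum_{n=1}^{n_0}\mathcal A_n\Lambda^{1-n}\bM_N\cdot\mathrm dW .
\end{equation}
The field $V_N$ is a finite sum of the terms $\lambda_k^{-1}(\lambda_k+\lambda_{k'})^{-1}X_{k'}X_k\,\sigma_{k'}\cdot\nabla\sigma_k$. Those with $k=k'$ vanish, so It\^o's product rule produces no covariation term:
\begin{equation}\label{eq:dV}
\mathrm dV_N=-Z_{\sim N}\cdot\nabla Y_N\dd t+\bV_N\cdot\mathrm dW ,
\end{equation}
where
\[
\bV_N:=\int_0^\infty\Big[\big(e^{-s\Lambda}\Lambda\bM_{\sim N}\big)\cdot\nabla\big(e^{-s\Lambda}Y_N\big)
+\big(e^{-s\Lambda}Z_{\sim N}\big)\cdot\nabla\big(e^{-s\Lambda}\bM_N\big)\Big]\dd s .
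\]
In both integrals the second factor decays like $e^{-csN^z}$. Hence \eqref{eq:bern} and \eqref{eq:sizes} give, for $l\le2$,
\begin{equation}\label{eq:Vsize}
\|\nabla^lV_N\|_\infty\lesssim N^{l-\rho-z+O(\eta)},\qquad
\|\nabla^l\bV_N\|_\infty\lesssim N^{l-\alpha-\theta+O(\eta)} .
\end{equation}
The time increments of $\nabla^lV_N$ carry the extra factor $(N^z|t-t'|)^a$.

\medskip
\noindent\textbf{Step 3: size of the correctors.}
Let $\delta'\in(0,\delta]$, to be fixed in Step~5. We show by induction on $N$ that, for a constant $C_*$ independent of $N_0$ and for all large $N_0$,
\begin{equation}\label{eq:ind}
\begin{gathered}
\|\nabla^l\chi_N\|_\infty\le C_*N^{l-1-\theta+\eta}\quad(l\le2),\\
\|\nabla\chi_N(t)-\nabla\chi_N(t')\|_\infty\le C_*N^{-\theta+\eta}(N^z|t-t'|)^a .
\end{gathered}
\end{equation}
Assume \eqref{eq:ind} for all smaller frequencies. Then $|P_N-I|\le C_*\sum_{N'\ge N_0}(N')^{-\theta+\eta}$. By \eqref{eq:gain}, also $\operatorname{osc}_NP_N+N^{-1}|\nabla P_N|\lesssim C_*N^{-\theta-6\eta}$. If $N_0$ is large in terms of $C_*$ and $\delta'$, we get
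\begin{equation}\label{eq:P}
|P_N-I|\le\delta',\qquad \operatorname{osc}_NP_N+N^{-1}|\nabla P_N|\le N^{-\theta-5\eta}.
\end{equation}
The rest of this step uses only \eqref{eq:P}, so its constants do not involve $C_*$.

By \eqref{eq:moll}, we have $|\Psi_N-I|\le\delta'$ and
\begin{equation}\label{eq:Psi}
|\partial_t^i\nabla^l\Psi_N|\lesssim s_N^{-i}N^{l-\theta-5\eta}\quad(i+l\ge1),\qquad
|\partial_t^i\nabla^l\bar v_N|\lesssim s_N^{-i}N^l\quad(i,l\ge0).
\end{equation}
Since $s_N^{-1}N^{-\theta}\le N$, the coefficients of $\mathcal A_n$ satisfy
\begin{equation}\label{eq:coef}
|\partial_t^i\nabla^lc_{n,j}|\lesssim N^{1-|j|}s_N^{2-n}\,s_N^{-i}N^l\qquad(2\le n\le n_0+1).
\end{equation}
Indeed, for $n=2$ the coefficients are $\partial_t\Psi_N+\bar v_N\cdot\nabla\Psi_N$ and the products of $\Psi_N$ with components of $\bar v_N$. Each further application of $\partial_t+\bar v_N\cdot\nabla$ costs a factor $s_N^{-1}+N\le2s_N^{-1}$.

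Combining \eqref{eq:coef} with \eqref{eq:sizes} and \eqref{eq:Vsize}, and using $\beta+z=1+\theta$, we obtain for $l\le2$
\begin{equation}\label{eq:pieces}
\begin{aligned}
\|\nabla^l(\Psi_NY_N)\|_\infty&\lesssim N^{l-1-\theta+\eta},&
\|\nabla^l(\chi_N^1-\Psi_NY_N)\|_\infty&\lesssim N^{l-z-\theta+\eta},\\
\|\nabla^l\chi_N^2\|_\infty&\lesssim N^{l-\rho-z+O(\eta)},\qquad&
\|\nabla^l\mathcal A_{n_0+1}Y_{N,n_0}\|_\infty&\lesssim N^{l-2}.
\end{aligned}
\end{equation}
As $\rho+z=1+2\theta$, this proves the first line of \eqref{eq:ind} for small $\eta$. In a time increment of $\nabla\chi_N$, the difference falls either on a derivative of $Y_{N,n}$ or $V_N$, or on a coefficient. In the latter case it gains $\min\{1,|t-t'|/s_N\}\le(N^z|t-t'|)^a$. This proves the second line. We take $C_*$ to be the resulting constant, which closes the induction.

Consequently $\chi:=\sum_{N\ge N_0}\chi_N$ converges in $C^1$, uniformly on $[0,\tau]$, and $\|\nabla\chi\|_\infty\le\delta'$.

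\medskip
\noindent\textbf{Step 4: the drift.}
All series here converge absolutely and uniformly, so we may regroup:
\[
Z+\sum_{N\ge N_0}Z_{\gg N}\cdot\nabla\chi_N=\sum_{N<N_0}Z_N+\sum_{N\ge N_0}P_NZ_N .
\]
With \eqref{eq:dchi1} and \eqref{eq:dV}, this shows that the drift of $\mathrm d\Phi+v\cdot\nabla\Phi\dd t$ is
\[
b=u+\sum_{N<N_0}Z_N+\sum_{N\ge N_0}\sum_{i=1}^6b_N^i,
\]
where
\begin{align*}
b_N^1&=\mathcal A_{n_0+1}Y_{N,n_0},\\
b_N^2&=(P_N-\Psi_N)Z_N,\\
b_N^3&=(Z_{\ll N}-\mathcal S_NZ_{\ll N})\cdot\nabla\chi_N^1,\\
b_N^4&=Z_{\sim N}\cdot\nabla(\chi_N^1-\Psi_NY_N)+(Z_{\sim N}\cdot\nabla\Psi_N)Y_N+(\partial_t\Psi_N)V_N,\\
b_N^5&=(u+Z_{\ll N}+Z_{\sim N})\cdot\nabla\chi_N^2,\\
b_N^6&=(u-\mathcal S_Nu)\cdot\nabla\chi_N^1 .
\end{align*}
The term $\Psi_N(Z_{\sim N}\cdot\nabla Y_N)$, whose size is at least critical, has been cancelled by the drift of $\chi_N^2$.

For $l=0,1$, the bounds \eqref{eq:oscZ} and \eqref{eq:Vsize}--\eqref{eq:pieces} give
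\[
\sum_{i=1}^3\|\nabla^lb_N^i\|_\infty\lesssim N^{l-\rho-4\eta},\qquad
\|\nabla^lb_N^4\|_\infty\lesssim N^{l-\rho-(z-1)+O(\eta)} .
\]
For $b_N^4$ we used $\theta>z-1$ and $|\nabla^l\partial_t\Psi_N|\lesssim N^{l+1}$. By interpolation, the $C^\gamma$ norms of these four terms are $\lesssim N^{-3\eta}$ when $\eta$ is small.

The first factor of $b_N^5$ is bounded, and its $C^\gamma$ norm is $\lesssim N^{\gamma+O(\eta)}$. Hence $\|b_N^5\|_{C^\gamma}\lesssim N^{-(z-1)+O(\eta)}$.

Finally, $|u-\mathcal S_Nu|\lesssim N^{-\gamma/2}$ and $[u-\mathcal S_Nu]_\gamma\lesssim1$. Therefore
\[
\|b_N^6\|_{C^\gamma}\lesssim N^{\gamma/2-\theta+\eta}+N^{-\theta+\eta}\lesssim N^{-(z-1)/2+O(\eta)} .
\]
All six terms are summable in $N$, so $\|b\|_{C^\gamma}\le C$.

\medskip
\noindent\textbf{Step 5: the noise.}
The martingale coefficient of $\chi_N$ is
\[
\bB_N=\Psi_N\bM_N+\sum_{n=2}^{n_0}\mathcal A_n\Lambda^{1-n}\bM_N+\Psi_N\bV_N .
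\]
By \eqref{eq:bern}, \eqref{eq:Vsize}, \eqref{eq:Psi} and \eqref{eq:coef},
\[
\|\nabla^l(\bB_N-\bM_N)\|_\infty\lesssim\big(\delta'+N^{-(z-1)+O(\eta)}\big)N^{l-\alpha}\qquad(l=0,1).
\]
Since $0<\alpha<1$, we have $\sum_NN^{-\alpha}\min\{1,Nr\}\lesssim r^\alpha$. Thus $\bB:=\sum_{N\ge N_0}\bB_N$ converges uniformly, and
\[
\|\bB-\bM\|_{C^\alpha}\lesssim\delta'+N_0^{-(z-1)/2}.
\]
Choose $\delta'$ small, and then $N_0$ large. Uniform convergence of the series justifies summing the It\^o differentials, and \eqref{eq:dPhi} follows.
\end{proof}

\subsection{The noise quadratic form}

Fix a nonzero, nonnegative, radial $\psi_0\in C_c^\infty(B_{1/2})$ and let $\psi=\psi_0*\psi_0$. Set
\[
G_\ell(r):=\ell^{2-2\alpha}\psi(\ell r),\qquad G:=\int_1^\infty G_\ell\,\frac{\mathrm d\ell}\ell .
\]
The kernel $G$ is supported in $\overline{B_1}$, and $G(r)=c_\psi|r|^{2\alpha-2}+(\text{smooth function})$ with $c_\psi>0$. Since $\widehat\psi\ge0$ decays rapidly and $\widehat\psi(0)>0$,
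\begin{equation}\label{eq:Ghat}
\widehat G(n)=\int_1^\infty\ell^{-2\alpha}\widehat\psi(n/\ell)\,\frac{\mathrm d\ell}\ell\simeq\langle n\rangle^{-2\alpha}.
\end{equation}
We lift periodic functions to $\R^2$. For a kernel $k(x,y)$ that is invariant under simultaneous translation of $x$ and $y$ by $2\pi\Z^2$, we write
\[
\langle k\rangle_\xi:=\int_{[0,2\pi)^2}\int_{\R^2}k(x,y)\xi(x)\xi(y)\dd y\dd x .
\]
For a field $\bB$, let
\[
\mathcal D_{\bB}(x,y):=\sum_k\big(B_k(x)-B_k(y)\big)\otimes\big(B_k(x)-B_k(y)\big).
\]

\begin{lemma}[The white-noise symbol]\label{lem:white}
Let $\bM=\sum_{N\ge N_0}\bM_N$. There are $c_1>0$, independent of $N_0$, and $C=C(N_0)$ such that for all $\xi\in\Ls^2$,
\[
\Big\langle\tfrac12\nabla^2G(x-y):\mathcal D_{\bM}(x,y)\Big\rangle_\xi\le-4c_1\|\xi\|_{\Hs^{-\rho}}^2+C\|\xi\|_{\Hs^{-\alpha}}^2 .
\]
\end{lemma}

\begin{proof}
With $r=x-y$ and $q(\zeta)=4\kappa^2\lambda^{-1}|\zeta|^{-2-2\alpha}e_\zeta\otimes e_\zeta$, we have
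\[
\mathcal D_{\bM}=\sum_{|m|\ge N_0}q(m)\big(1-\cos(m\cdot r)\big).
\]
Cut $q$ off smoothly near $\zeta=0$. The Fourier transform of the result is smooth away from the origin, and decays rapidly with all its derivatives. By Poisson summation, for $|r|\le2$,
\[
\mathcal D_{\bM}=\int_{\R^2}q(\zeta)\big(1-\cos(\zeta\cdot r)\big)\dd\zeta+E(r).
\]
Here $E$ is smooth and even, and $E(0)=0$. It also accounts for the cutoff and for the modes $|m|<N_0$. The integral is isotropic, divergence-free and homogeneous of degree $2\alpha$. It therefore equals
\[
c|r|^{2\alpha}\Big((1+2\alpha)I-2\alpha\frac{r\otimes r}{|r|^2}\Big),\qquad c>0 .
\]
Contracting this matrix with $\nabla^2|r|^{2\alpha-2}$ gives $c(2\alpha-2)(4\alpha-2)|r|^{2\rho-2}$. The coefficient is negative because $1/2<\alpha<1$.

Thus the kernel in the statement equals $-c'|r|^{2\rho-2}$, with $c'>0$ independent of $N_0$, plus finitely many remainders. Each remainder is a smooth function times a function that is smooth away from $0$ and homogeneous of degree at least $2\alpha-2$. Multiply by a cutoff equal to $1$ on $B_1$ and supported in $B_2$. The Fourier transform of the main term is $-c''|n|^{-2\rho}$, $c''>0$, up to a rapidly decaying error. Those of the remainders are $O(\langle n\rangle^{-2\alpha})$. Parseval's identity finishes the proof.
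\end{proof}

The perturbation caused by $\Phi$ is not a convolution. We control it with the following norms. For $\ell\ge1$ and $0<s\le1$, let $|k|_{\ell,s}$ be the least constant $A$ such that
\begin{gather*}
|k(x,y)|\le A,\qquad |k(x',y)-k(x,y)|\le A(\ell|x'-x|)^s,\qquad |k(x,y')-k(x,y)|\le A(\ell|y'-y|)^s,\\
|k(x',y')-k(x',y)-k(x,y')+k(x,y)|\le A(\ell|x'-x|)^s(\ell|y'-y|)^s .
\end{gather*}
These are required whenever $|x'-x|,|y'-y|\le1/\ell$ and all pairs involved lie in $\{|x-y|\le4/\ell\}$. The norms increase with $s$. They satisfy $|kk'|_{\ell,s}\le4|k|_{\ell,s}|k'|_{\ell,s}$, also for bounded bilinear products of Hilbert-valued kernels. Moreover,
\begin{equation}\label{eq:diffker}
\big|\ell^s\big(f(x)-f(y)\big)\big|_{\ell,s}\le4[f]_s .
\end{equation}
By Lemma~\ref{lem:bilinear}, if the kernels $k_\ell$ are supported in $\{|x-y|\le2/\ell\}$ and $0<s'<s$, then
\begin{equation}\label{eq:bilinear}
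\int_1^\infty\ell^{2-2s'}|\langle k_\ell\rangle_\xi|\,\frac{\mathrm d\ell}\ell\le C_{s,s'}\sup_\ell|k_\ell|_{\ell,s}\,\|\xi\|_{\Hs^{-s'}}^2 .
\end{equation}

\begin{theorem}[Coercivity estimate]\label{thm:coercive}
There is $\delta\in(0,1/2]$, independent of $N_0$, with the following property. Let $\Phi=\mathrm{id}+\chi$, $b$, $\bB$ satisfy \eqref{eq:Phibounds}, and set
\[
\mathcal H(x,y):=\nabla G\big(\Phi(x)-\Phi(y)\big)\cdot\big(b(x)-b(y)\big)+\tfrac12\nabla^2G\big(\Phi(x)-\Phi(y)\big):\mathcal D_{\bB}(x,y).
\]
Then, for all $\xi\in\Ls^2$,
\begin{equation}\label{eq:coercive}
\langle\mathcal H\rangle_\xi\le-2c_1\|\xi\|_{\Hs^{-\rho}}^2+C\|\xi\|_{\Hs^{-\alpha}}^2,
\end{equation}
where $C$ depends on $N_0$, $\eta$ and the bound for $\|b\|_{C^\gamma}$.
\end{theorem}

\begin{proof}
\textbf{Step 1: preliminaries.}
Since $|\Phi(x)-\Phi(y)|\ge|x-y|/2$, the kernels $\Theta^j_\ell(x,y):=(\nabla^j\psi)\big(\ell(\Phi(x)-\Phi(y))\big)$ are supported in $\{|x-y|\le2/\ell\}$. Their derivatives $\nabla_x$, $\nabla_y$ and $\nabla_x\nabla_y$ involve only first derivatives of $\Phi$. Hence, for $j=1,2$,
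\begin{equation}\label{eq:Theta}
|\Theta_\ell^j|_{\ell,1}\le C,\qquad \big|\Theta_\ell^j-(\nabla^j\psi)(\ell(x-y))\big|_{\ell,1}\le C\delta .
\end{equation}
Let $\mathcal H_\ell$ denote $\mathcal H$ with $G_\ell$ in place of $G$. For $|x-y|\le2$,
\begin{equation}\label{eq:dom}
\int_1^\infty|\mathcal H_\ell(x,y)|\,\frac{\mathrm d\ell}\ell\le C\big(|x-y|^{2\alpha-3+\gamma}+|x-y|^{4\alpha-4}\big)\le C|x-y|^{2\rho-2}.
\end{equation}
This bound is integrable, so $\langle\mathcal H\rangle_\xi=\int_1^\infty\langle\mathcal H_\ell\rangle_\xi\dd\ell/\ell$.

\medskip
\noindent\textbf{Step 2: the second-order term.}
Write
\[
\nabla^2G_\ell\big(\Phi(x)-\Phi(y)\big):\mathcal D_{\bB}-\nabla^2G_\ell(x-y):\mathcal D_{\bM}=\ell^{2-2\rho}k_\ell,
\]
so that
\[
k_\ell=\Theta_\ell^2:\ell^{2\alpha}\mathcal D_{\bB}-(\nabla^2\psi)(\ell(x-y)):\ell^{2\alpha}\mathcal D_{\bM}.
\]
By \eqref{eq:bern}, $[\bM]_\alpha$ is bounded independently of $N_0$. So \eqref{eq:Phibounds}, \eqref{eq:diffker} and \eqref{eq:Theta} give $|k_\ell|_{\ell,\alpha}\le C\delta$, with $C$ independent of $N_0$. As $\rho<\alpha$, estimate \eqref{eq:bilinear} bounds the total contribution of these kernels by $C\delta\|\xi\|_{\Hs^{-\rho}}^2$. We choose $\delta$ so that $C\delta\le c_1$.

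\medskip
\noindent\textbf{Step 3: the first-order term.}
With $s'=(\rho+\gamma)/2\in(\rho,\gamma)$,
\[
\nabla G_\ell\big(\Phi(x)-\Phi(y)\big)\cdot\big(b(x)-b(y)\big)=\ell^{2-2s'}\,\Theta_\ell^1\cdot\ell^\gamma\big(b(x)-b(y)\big).
\]
By \eqref{eq:bilinear} with $s=\gamma$, this contributes at most
\[
C[b]_\gamma\|\xi\|_{\Hs^{-s'}}^2\le c_1\|\xi\|_{\Hs^{-\rho}}^2+C\|\xi\|_{\Hs^{-\alpha}}^2 .
\]
Adding Steps 2 and 3 to Lemma~\ref{lem:white} gives \eqref{eq:coercive}.
\end{proof}

\begin{remark}[Role of the exponents]
The condition $z>1$ says that an eddy of size $1/N$ decorrelates before a bounded velocity can sweep a particle across it. This makes the expansion defining $\chi_N^1$ gain at every order. The condition $\alpha<1$ says that the effective white noise is rough, and it gives the negative sign in Lemma~\ref{lem:white}. Together they force $\beta<1/2$.
\end{remark}

\section{Uniform stability estimate}\label{sec:stab}

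\begin{theorem}[$\Hs^{-\alpha}$ stability]\label{thm:stab}
Let $(u,\tau)$ be $R$-admissible. Let $\xi$ be an adapted, weakly continuous $\Ls^2$-valued process such that
\[
\partial_t\xi+\dv\big((u+Z)\xi\big)=\dv f\qquad\text{in distributions on }(0,\tau)\times\T^2,
\]
with $f$ progressively measurable. Suppose that, on $\{\tau>0\}$ and for almost every $t\le\tau$,
\[
\|\xi(t)\|_2\le R,\qquad \|f(t)\|_2\le R\|\xi(t)\|_{\Hs^{-\gamma}}+\mathsf e(t),
\]
and that
\[
\mathcal E:=\E\Big[\mathbf 1_{\tau>0}\|\xi(0)\|_{\Hs^{-\alpha}}^2+\int_0^\tau\mathsf e^2\dd t\Big]<\infty .
\]
Then there is $C=C(R,\eta)$ such that, for every stopping time $\tau'\le\tau$,
\begin{equation}\label{eq:stab}
\E\Big[\mathbf 1_{\tau>0}\|\xi(\tau')\|_{\Hs^{-\alpha}}^2+\int_0^{\tau'}\|\xi\|_{\Hs^{-\rho}}^2\dd t\Big]\le C\mathcal E .
\end{equation}
In particular, for every $r>0$,
\begin{equation}\label{eq:max}
\PP\Big[\tau>0,\ \sup_{t\le\tau}\|\xi(t)\|_{\Hs^{-\alpha}}>r\Big]\le\frac{C\mathcal E}{r^2}.
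\end{equation}
\end{theorem}

\begin{proof}
Take $\delta$ from Theorem~\ref{thm:coercive}, and then $\Phi,b,\bB$ from Proposition~\ref{prop:Phi}. We work on the event $\{\tau>0\}\in\mathcal F_0$.

\medskip
\noindent\textbf{Step 1: the modified energy.}
Since $\|\nabla\chi\|_\infty\le1/2$, the map $\Phi(t,\cdot)$ is a $C^1$ diffeomorphism of $\T^2$. Composition with it and with its inverse is bounded on $\Ls^2$ and on $\Hs^1$, hence on $\Hs^s$ for $0\le s\le1$. Define $\mu(t)$ by $\langle\mu,\varphi\rangle=\langle\xi,\varphi\circ\Phi\rangle$. By duality, $\|\mu\|_{\Hs^{-s}}\simeq\|\xi\|_{\Hs^{-s}}$ for these $s$. Hence \eqref{eq:Ghat} gives
\begin{equation}\label{eq:F}
\begin{gathered}
F:=\big\langle G(\Phi(x)-\Phi(y))\big\rangle_\xi=\langle\mu,G*\mu\rangle\simeq\|\xi\|_{\Hs^{-\alpha}}^2,\\
\big\|\nabla[(G*\mu)\circ\Phi]\big\|_2\le C\|\mu\|_{\Hs^{1-2\alpha}}\le C\|\xi\|_{\Hs^{-\rho}} .
\end{gathered}
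\end{equation}

\medskip
\noindent\textbf{Step 2: It\^o's formula.}
Let $G^L=\int_1^LG_\ell\dd\ell/\ell$, which is smooth. Let $F^L$ and $\mathcal H^L$ be the corresponding objects, and set $\Gamma(t,x,y)=G^L(\Phi(t,x)-\Phi(t,y))$ and $v=u+Z$. For fixed $(x,y)$, It\^o's formula and \eqref{eq:dPhi} give
\[
\mathrm d\Gamma=\big[\mathcal H^L-v(x)\cdot\nabla_x\Gamma-v(y)\cdot\nabla_y\Gamma\big]\dd t
+\nabla G^L\big(\Phi(x)-\Phi(y)\big)\cdot\big(\bB(x)-\bB(y)\big)\cdot\mathrm dW .
\]
Let a superscript $\epsilon$ denote mollification in space. For each $x$, the process $\xi^\epsilon(t,x)$ is absolutely continuous, with derivative $-\dv(v\xi-f)^\epsilon$. Apply the product rule to $\Gamma\,\xi^\epsilon(x)\xi^\epsilon(y)$, integrate in $(x,y)$, and move the divergence onto $\Gamma$. Since $\Gamma$ is $C^1$ in space and all coefficients are bounded, we can let $\epsilon\to0$. The terms containing $v$ cancel, and
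\[
\mathrm dF^L=\Big(\langle\mathcal H^L\rangle_\xi-2\int_{\T^2}f\cdot\nabla[(G^L*\mu)\circ\Phi]\dd x\Big)\dd t+\mathrm d\mathcal M^L\qquad\text{on }[0,\tau].
\]
Here $\mathcal M^L$ is a martingale with bounded integrand.

\medskip
\noindent\textbf{Step 3: conclusion.}
Multiply by $e^{-C_1t}$, integrate up to $\tau'$ and take expectations. By \eqref{eq:dom} and $\|\xi\|_2\le R$, dominated convergence lets us send $L\to\infty$. By \eqref{eq:coercive} and \eqref{eq:F}, the limiting drift is at most
\[
-2c_1\|\xi\|_{\Hs^{-\rho}}^2+C\|\xi\|_{\Hs^{-\alpha}}^2+C\big(R\|\xi\|_{\Hs^{-\gamma}}+\mathsf e\big)\|\xi\|_{\Hs^{-\rho}}
\le-c_1\|\xi\|_{\Hs^{-\rho}}^2+C_1F+C\mathsf e^2 .
\]
The last inequality uses $\gamma>\rho$ and interpolation, and it fixes $C_1$. This proves \eqref{eq:stab}.

The embedding $\Ls^2\subset\Hs^{-\alpha}$ is compact, so $\xi$ is continuous in $\Hs^{-\alpha}$. Choosing $\tau'$ as the minimum of $\tau$ and the first time at which $\|\xi\|_{\Hs^{-\alpha}}\ge r$ gives \eqref{eq:max}.
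\end{proof}

\section{Well-posedness and convergence of the fully discrete scheme}\label{sec:conv}

In this section $p<\infty$ satisfies \eqref{eq:range}; equivalently, $1-2/p>\rho$. The data $\omega_0\in\Ls^p$ and $g\in\Ls^\infty(0,T;\Ls^p)$ are deterministic and have mean zero.

\begin{definition}[Adapted solution]
An \emph{adapted solution} of \eqref{eq:euler} is an $(\mathcal F_t)$-adapted process $\omega$ such that, almost surely, $\sup_{t\le T}\|\omega(t)\|_p<\infty$ and
\[
\langle\omega(t),\varphi\rangle=\langle\omega_0,\varphi\rangle+\int_0^t\big\langle\omega,(\K\omega+Z)\cdot\nabla\varphi\big\rangle\dd s+\int_0^t\langle g,\varphi\rangle\dd s
\]
for all $t\le T$ and all $\varphi\in C^\infty(\T^2)$.
\end{definition}

The filtration may be larger than the one generated by $Z$. We impose no moment bound, energy inequality or renormalization property. For $\nu\in(0,1]$, let $\omega^\nu$ be the solution of \eqref{eq:euler} with $\nu\Delta\omega^\nu$ added to the right-hand side. We write $E_j=O_{\PP}(r_j)$ if $\sup_j\PP[E_j>Ar_j]\to0$ as $A\to\infty$.

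\begin{theorem}[Well-posedness and convergence]\label{thm:main}
Assume \eqref{eq:range}, and let $\kappa,\lambda>0$ be arbitrary.
\begin{enumerate}
\item[\textup{(i)}] Equation \eqref{eq:euler} has an adapted solution $\omega$, and any two adapted solutions are indistinguishable. The solution is a measurable function of $Z$, so its law is unique as well.
\item[\textup{(ii)}] The Navier--Stokes solutions satisfy
\[
\sup_{t\le T}\|\omega^\nu(t)-\omega(t)\|_{\Hs^{-\alpha}}=O_{\PP}(\nu^{1/2}).
\]
\item[\textup{(iii)}] If $g=0$ and $0<\beta'<\beta$, the solutions of the scheme \eqref{eq:scheme} satisfy
\[
\sup_{t\le T}\|\omega_h(t)-\omega(t)\|_{\Hs^{-\alpha}}=O_{\PP}\big(h^{\beta'}+\Dt^{\beta'/z}\big).
\]
\item[\textup{(iv)}] If the initial data $\omega_{0,j}$ are bounded in $\Ls^p$, the corresponding solutions satisfy
\[
\sup_{t\le T}\|\omega_j(t)-\omega(t)\|_{\Hs^{-\alpha}}=O_{\PP}\big(\|\omega_{0,j}-\omega_0\|_{\Hs^{-\alpha}}\big).
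\]
\end{enumerate}
In particular, the velocities converge in $C([0,T];\Ls^2)$ at the same rates.
\end{theorem}

The proof occupies the next three subsections. Fix $\eta$ small enough for Section~\ref{sec:coercive}, and such that $\gamma=\rho+\eta\le1-2/p$. For part (iii) we also require $\eta\le\beta-\beta'$.

\subsection{Viscous approximations and time regularity}

Fix $\nu>0$ and a continuous divergence-free path $Z$. Mollifying $Z$ and the data, and using the usual estimates for the 2D Navier--Stokes equations, gives a solution $\omega^\nu\in C([0,T];\Ls^2)\cap\Ls^2(0,T;\Hs^1)$ with
\begin{equation}\label{eq:visc}
\|\omega^\nu(t)\|_p\le\|\omega_0\|_p+\int_0^T\|g\|_p\dd s,\qquad \nu\int_0^T\|\nabla\omega^\nu\|_2^2\dd s\le C .
\end{equation}
The constants depend neither on $Z$ nor on $\nu$. The $\Ls^2$ estimate for the difference of two solutions shows that $\omega^\nu$ is unique and depends continuously on $Z\in C([0,t]\times\T^2)$. Hence $\omega^\nu$ is adapted to the filtration generated by $Z$.

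\begin{lemma}[H\"older continuity of the velocity]\label{lem:holder}
Let $\omega$ be an adapted solution, or one of the $\omega^\nu$. If $\mathcal R_\eta(t)\le R$ and $\sup_{s\le t}\|\omega(s)\|_p\le R$, then $\|\K\omega\|_{C^{\gamma/2,\gamma}([0,t]\times\T^2)}\le C_R$, uniformly in $\nu$.
\end{lemma}

\begin{proof}
The velocity $u=\K\omega$ is bounded in $W^{1,p}\subset C^{1-2/p}$. By the equation and \eqref{eq:Zholder}, $\partial_s\omega$ is bounded in $W^{-2,p}$, so $u$ is Lipschitz in time with values in $W^{-1,p}$. Splitting smoothly at frequency $N$ gives
\[
\|u(s)-u(s')\|_\infty\le C_R\big(N^{1+2/p}|s-s'|+N^{-1+2/p}\big).
\]
Take $N\simeq|s-s'|^{-1/2}$.
\end{proof}

\subsection{Localization and comparison}

Let $\omega$ be an adapted solution, in which case we put $\nu=0$, or let $\omega=\omega^\nu$. Let $\omega'$ be an adapted, weakly continuous, mean-zero process with bounded paths in $\Ls^p$ and deterministic initial value, such that
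\[
\partial_t\omega'+\dv\big((\K\omega'+Z)\omega'\big)=g+\dv f' .
\]
Define the stopping time
\[
\tau_R:=T\wedge\inf\Big\{t:\ \mathcal R_\eta(t)+\sup_{s\le t}\big(\|\omega(s)\|_p+\|\omega'(s)\|_p\big)>R\Big\}.
\]
By lower semicontinuity, the quantity in braces is at most $R$ on $[0,\tau_R]$ whenever $\tau_R>0$. Also $\PP[\tau_R<T]\to0$ as $R\to\infty$. This convergence is uniform over any family of pairs $(\omega,\omega')$ with a common deterministic $\Ls^p$ bound.

By Lemma~\ref{lem:holder}, the pair $(\K\omega,\tau_R)$ is $C_R$-admissible. The difference $\xi=\omega-\omega'$ solves
\[
\partial_t\xi+\dv\big((\K\omega+Z)\xi\big)=\dv\big(\nu\nabla\omega-f'-\omega'\,\K\xi\big).
\]
H\"older's inequality and the embedding $\Hs^{2/p}\subset\Ls^{2p/(p-2)}$ give
\[
\|\omega'\,\K\xi\|_2\le C\|\omega'\|_p\|\xi\|_{\Hs^{-1+2/p}}\le CR\|\xi\|_{\Hs^{-\gamma}} .
\]
So Theorem~\ref{thm:stab} applies with $\mathsf e=\nu\|\nabla\omega\|_2+\|f'\|_2$. Using \eqref{eq:visc}, we obtain for all $r>0$
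\begin{equation}\label{eq:compare}
\PP\Big[\sup_{t\le T}\|\xi(t)\|_{\Hs^{-\alpha}}>r\Big]\le\PP[\tau_R<T]
+\frac{C_R}{r^2}\Big(\|\xi(0)\|_{\Hs^{-\alpha}}^2+\nu+\E\int_0^{\tau_R}\|f'\|_2^2\dd t\Big).
\end{equation}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{Uniqueness.} For two adapted solutions with the same data, the bracket in \eqref{eq:compare} vanishes. Let $R\to\infty$ and then $r\to0$.

\medskip
\noindent\textbf{Existence.} Apply \eqref{eq:compare} to $\omega^\nu$ and $\omega^{\nu'}$, with $f'=\nu'\nabla\omega^{\nu'}$. By \eqref{eq:visc}, the bracket is at most $C(\nu+\nu')$. Hence $(\omega^\nu)$ is Cauchy in probability in $C([0,T];\Hs^{-\alpha})$ as $\nu\to0$. Its limit $\omega$ is adapted, is a measurable function of $Z$, and satisfies the first bound in \eqref{eq:visc}.

Along a subsequence, almost surely, $\omega^\nu(t)\rightharpoonup\omega(t)$ in $\Ls^p$ for every $t$, and $\K\omega^\nu\to\K\omega$ uniformly. Since $Z$ is bounded, we can pass to the limit in the weak formulation. This proves (i).

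\medskip
\noindent\textbf{Rates.} Parts (ii) and (iv) follow from \eqref{eq:compare}, by choosing first $R$ and then $A$ large. For (iii), take $\omega'=\omega_h$ and $f'=f_h$. Lemma~\ref{lem:scheme} bounds the integral in \eqref{eq:compare} by $C_R(h^{2\beta'}+\Dt^{2\beta'/z})$. By the Poincar\'e inequality on cells, duality and interpolation,
\[
\|\omega_0-\omega^0\|_{\Hs^{-\alpha}}\le Ch^\alpha\|\omega_0\|_2,
\]
and $\alpha>\beta'$. This completes the proof.
\end{proof}

\begin{remark}[A fixed realization]
If $\sum_n\nu_n<\infty$, then \eqref{eq:max} and the Borel--Cantelli lemma show that $\omega^{\nu_n}\to\omega$ almost surely. So for given data, almost every realization of $Z$ is a H\"older continuous velocity field for which this sequence of deterministic Navier--Stokes solutions converges.
\end{remark}

\begin{remark}[What is not proved]
Uniqueness is proved among adapted solutions. We make no claim about solutions that anticipate the future of $Z$. The theorem does not cover the endpoint $\alpha=1-1/p$, or correlation times with $z\le1$, such as Kolmogorov's turnover time $z=2/3$. It also excludes $p\le2$, and hence the general finite-energy data of \cite{CKP}, because Proposition~\ref{prop:Phi} needs a H\"older continuous velocity. The rates are not claimed to be optimal.
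\end{remark}

\appendix
\section{Technical results}

\begin{lemma}[Size of the dyadic blocks]\label{lem:gauss}
For every $\eta\in(0,\beta)$, we have $\mathcal R_\eta(T)<\infty$ almost surely.
\end{lemma}

\begin{proof}
For each $x$,
\[
\E|Z_N(t,x)|^2\le CN^{-2\beta},\qquad \E|Z_N(t,x)-Z_N(t',x)|^2\le CN^{-2\beta}N^z|t-t'| .
\]
By Gaussian moment bounds and Bernstein's inequality $\|f\|_\infty\le CN^{2/q}\|f\|_q$,
\[
\E\|Z_N(t)\|_\infty^q\le C_qN^{2-\beta q},\qquad
\E\|Z_N(t)-Z_N(t')\|_\infty^q\le C_qN^{2-\beta q}(N^z|t-t'|)^{q/2}.
\]
Choose $q$ with $a<1/2-1/q$ and $\eta q>2+z$. Cover $[0,T]$ by $O(N^z)$ overlapping intervals of length $2N^{-z}$, and apply Kolmogorov's criterion on each in the rescaled time $N^zt$. Increments over times longer than $N^{-z}$ are bounded by twice the supremum. Thus the $N$-th term in the definition of $\mathcal R_\eta(T)$ has $q$-th moment at most $CN^{2+z-\eta q}$. This is summable over dyadic $N$.
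\end{proof}

\begin{lemma}[Rough kernels on negative Sobolev spaces]\label{lem:bilinear}
Let $0<s'<s\le1$, and let the kernels $k_\ell$, $\ell\ge1$, be supported in $\{|x-y|\le2/\ell\}$. Then \eqref{eq:bilinear} holds for all $\xi\in\Ls^2$.
\end{lemma}

\begin{proof}
Assume $|k_\ell|_{\ell,s}\le1$ and fix $\ell$. Let $\mathsf T$ be the operator on $\Ls^2(\T^2)$ with kernel $\ell^2k_\ell$, and let $\mathsf D_df=f(\cdot+d)-f$. The kernels of $\mathsf D_d\mathsf T$, $\mathsf T\mathsf D_{d'}$ and $\mathsf D_d\mathsf T\mathsf D_{d'}$ are first and mixed differences of $\ell^2k_\ell$. They are supported in at most four translates of $\{|x-y|\le2/\ell\}$. Schur's test gives
\[
\|\mathsf T\|\le C,\qquad \|\mathsf D_d\mathsf T\|+\|\mathsf T\mathsf D_d\|\le C(\ell|d|)^s,\qquad
\|\mathsf D_d\mathsf T\mathsf D_{d'}\|\le C(\ell|d|)^s(\ell|d'|)^s .
\]
For shifts of length at most $1/\ell$ this uses the definition of $|\cdot|_{\ell,s}$. For longer shifts it follows from $\|\mathsf D_d\|\le2$.

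Let $\xi_0$ be the part of $\xi$ with frequencies $|n|\le\ell$. For $i\ge1$, let $\xi_i$ be the part with $2^{i-1}\ell<|n|\le2^i\ell$. Then $\xi_i=\int\varphi_i(d)\,\mathsf D_d\xi_i\dd d$ for $i\ge1$, where $\varphi_i$ is a fixed mean-zero Schwartz function rescaled to length $(2^i\ell)^{-1}$. Since $\int|\varphi_i(d)|(\ell|d|)^s\dd d\le C2^{-is}$, we get
\[
|\langle\xi_i,\mathsf T\xi_{i'}\rangle|\le C2^{-(i+i')s}\|\xi_i\|_2\|\xi_{i'}\|_2\qquad(i,i'\ge0).
\]
Fix $s''\in(s',s)$. By the Cauchy--Schwarz inequality,
\[
\ell^2|\langle k_\ell\rangle_\xi|\le C\sum_i2^{-2is''}\|\xi_i\|_2^2\le C\sum_n\min\big\{1,(\ell/\langle n\rangle)^{2s''}\big\}|\widehat\xi(n)|^2 .
\]
It remains to note that
\[
\int_1^\infty\ell^{-2s'}\min\big\{1,(\ell/\langle n\rangle)^{2s''}\big\}\,\frac{\mathrm d\ell}\ell\le C\langle n\rangle^{-2s'} .\qedhere
\]
\end{proof}

\end{document}
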